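\documentclass[a4paper]{article}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
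\newcommand{\pol}{\operatorname{pol}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bO}{\breve O}
\newcommand{\bF}{\breve F}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\ep}{\epsilon}
\newcommand{\pair}[1]{\langle #1\rangle}

\title{Distinction by the Chevalley involution\\ and the metaplectic fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compare the symmetric space defined by the Chevalley involution of a split group $G$ with the double cover of $G$. For $G$ simply connected of type $A$, $D$, $E$ or $G_2$ we prove the fundamental lemma for this comparison, for the whole spherical Hecke algebra. It holds over local function fields of characteristic prime to $2|Z(G)|$, and over $p$-adic fields with $p$ large. As a consequence, generic cusp forms of principal series type on these covers have Shimura lifts over function fields.
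\end{abstract}

\section{Introduction}

\paragraph{Prasad's question.}
Let $F$ be a nonarchimedean local field, $G$ a reductive group over $F$, and $H$ the fixed group of an involution. According to Sakellaridis and Venkatesh \cite{sv}, a representation of $G(F)$ with an $H(F)$-invariant linear form ought to be a functorial lift from a group determined by $H\bs G$. When the involution is a Galois conjugation, Prasad \cite{pr} names this group: it is the twist of $H$ by the Chevalley involution. C.~Zhang \cite{zh} verified the resulting necessary conditions for regular depth-zero supercuspidal $L$-packets; see \cite{bp,wa} for later progress. For $\GL_n$ and unitary periods, the same lifting is detected by the relative trace formula of Jacquet and Ye. Its fundamental lemma is due to Ng\^o \cite{ngo1,ngo2} and Jacquet \cite{ja05}.

Prasad closes his introduction by asking which involutions come next. He points to Jacquet's proposal \cite{ja91} that representations of $\GL_n$ distinguished by an orthogonal group come from the \emph{double cover} of $\GL_n$. The general form of that example is the fixed group of the Chevalley involution itself. Such a space usually has spherical roots of type $N$, which are excluded in \cite{sv,sw}. We treat it in this paper.

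Let $G$ be split, almost simple and simply connected, of type $A$, $D$, $E$ or $G_2$. Fix a pinning, with Borel subgroup $B=TN$, simple roots $\alpha_1,\dots,\alpha_r$ and root subgroups $x_{\pm i}$. Number the simple roots so that, for some $r_0$, the first $r_0$ of them are pairwise orthogonal and so are the rest. Let $\chi_i:N\to\mathbb G_a$ be the coordinate along $\alpha_i$, and put $\chi=\sum\chi_i$. The Chevalley involution $C$ inverts $T$ and sends $x_i(c)$ to $x_{-i}(c)$. Put $\tau(g)=C(g)^{-1}$. The group $G$ acts on itself by $x\cdot g=\tau(g)xg$, and the orbit of $1$ is the symmetric space
$$X\simeq H\bs G,\qquad H=G^C.$$
For $G=E_8$ and $G=G_2$, the group $H$ has type $D_8$ and $A_1\times A_1$ respectively.

Let $\wt G(F)$ be the nontrivial double cover of $G(F)$ \cite{mat}. Unipotent subgroups lift to it canonically. The elements $w_i(a)=x_i(a)x_{-i}(-a^{-1})x_i(a)$ and $\wt h_i(a)=w_i(a)w_i(-1)$ of $\wt G(F)$ satisfy
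\begin{equation}\label{equ. steinberg}
\wt h_i(a)\wt h_i(b)=(a,b)\,\wt h_i(ab),\qquad
[\wt h_i(a),\wt h_j(b)]=(a,b)^{\pair{\alpha_i,\alpha_j^\vee}},
\end{equation}
where $(\ ,\ )$ is the quadratic Hilbert symbol. This is where the type of $G$ matters: in types $B$, $C$ and $F_4$ the cover splits over some root subgroups $\SL_2$. Fix a nontrivial additive character $\psi$ of $F$, and let $\gamma(a)$ be the Weil index of $\psi(ax^2)$. For $t=\prod\alpha_i^\vee(a_i)\in T(F)$ put
$$s(t)=\wt h_1(a_1)\cdots\wt h_r(a_r),\qquad
\Delta(t)=\prod_i|a_i|^{-1/2}\gamma(-a_i).$$
For $\Phi\in C_c^\infty(X(F))$ and genuine $f\in C_c^\infty(\wt G(F))$ consider the Kloosterman integrals
\begin{align*}
I(t,\Phi)&=\int_{N(F)}\Phi(t\cdot n)\,\psi(2\chi(n))\,dn,\\
J(t,f)&=\int_{N(F)^2}f\bigl(\tau(n_1)s(t)n_2\bigr)\,\psi\bigl(\chi(n_1)+\chi(n_2)\bigr)\,dn_1dn_2.
\end{align*}

Suppose that the residue characteristic $p$ is odd and that $\psi$ has conductor $O$, the ring of integers. Then $K=G(O)$ lifts uniquely to $\wt G(F)$. For a dominant coweight $\lambda$, let $h_\lambda$ be the characteristic function of $K\varpi^{-\lambda}K$. Let $f_{2\lambda}$ be the genuine $K$-bi-invariant function supported over $K\varpi^{-2\lambda}K$ with value $1$ at $s(\varpi^{-2\lambda})$. The formula
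$$\Sh(h_\lambda)=q^{-\pair{\rho,\lambda}}f_{2\lambda}$$
defines a homomorphism from the spherical Hecke algebra $\CH$ of $G(F)$ to that of $\wt G(F)$. It is the unramified Shimura correspondence (see \S\ref{subsec. proof}). The algebra $\CH$ acts on functions on $X(F)$ by $(h*\Phi)(x)=\int h(g)\Phi(x\cdot g^{-1})dg$. Let $\Phi_0$ be the characteristic function of $X(O)$. The following statement extends to $G$ the conjecture of Jacquet and Mao for $\GL_n$.

\begin{conj}\label{conj. main}
For all $h\in\CH$ and $t\in T(F)$,
$$J(t,\Sh(h))=\Delta(t)\,I(t,h*\Phi_0).$$
\end{conj}

For $\SL_2$ this is Sali\'e's evaluation of Kloosterman sums of half-integral weight, on which Jacquet's approach to Waldspurger's theorem rests \cite{ja87}. Mao \cite{mao} treated $\GL_3$. Do \cite{do} proved the identity for the unit element of $\GL_n$ in positive characteristic, and has also worked on general Hecke functions for that group. His proof uses Fourier transforms on spaces of matrices. We know of no earlier result in types $D_n$ ($n\geq4$), $E_6$, $E_7$, $E_8$ or $G_2$.

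\paragraph{Main results.}
Our main theorem is uniform in the type of $G$.

\begin{thm}\label{thm. fundamental lemma}
Conjecture \ref{conj. main} holds in each of the following cases.
\begin{enumerate}
\item $F$ has characteristic $p$, and $p$ does not divide $2|Z(G)|$.
\item $F$ has characteristic $0$, and $p$ exceeds a bound depending only on $G$.
\end{enumerate}
\end{thm}

We follow Ng\^o's method of perverse continuation \cite{ngo1}. Each side is the trace function of a complex on a space of divisors, and over reduced divisors the identity is Sali\'e's. It therefore suffices to show that neither complex has a constituent supported on the non-reduced divisors (Proposition \ref{prop. support}). Two new arguments replace the matrix computations. The first shows that both complexes are pure and self-dual. It compares the compactified spaces, locally in the smooth topology, with Drinfeld's compactification of $\Bun_N$. Comparisons of this kind go back to \cite{bfgm}, and were used with a single Whittaker character in \cite{ga,ly,ra}. The second bounds the stalks, using a Fourier transform and a fibration over Levi subgroups of rank one. The fibration is modelled on that of Braverman and Gaitsgory \cite{bg}.

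Now let $F_0$ be a global function field of characteristic prime to $2|Z(G)|$. Let $\BA$ be its ring of adeles, and $\psi$ a nontrivial character of $\BA/F_0$. We call a genuine cuspidal representation of $\wt G(\BA)$ \emph{generic} if the functional
$$W(\phi)=\int_{N(F_0)\bs N(\BA)}\phi(n)\,\psi(\chi(n))\,dn$$
does not vanish on it. We say that it has \emph{principal series type} if each of its local components has a nonzero Jacquet module along $B$. This includes all representations with Iwahori-fixed vectors at every place.

\begin{thm}\label{thm. shimura}
Let $\wt\pi$ be a generic genuine cuspidal representation of $\wt G(\BA)$ of principal series type. There is a nonzero automorphic form $\phi$ on $G(F_0)\bs G(\BA)$ with the following properties.
\begin{enumerate}
\item For almost all $v$, each $h\in\CH_v$ acts on $\phi$ by the scalar by which $\Sh(h)$ acts on the spherical vector of $\wt\pi_v$.
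\item If $\phi$ is cuspidal, then a translate of $\phi$ has a nonzero period over the stabilizer of some point of $X(F_0)$.
\end{enumerate}
\end{thm}

For $\GL_n$, the metaplectic correspondence was obtained from the Arthur--Selberg trace formula by Flicker and Kazhdan \cite{fk}. Theorem \ref{thm. shimura} covers, for example, the double cover of $E_8$. We do not prove smooth transfer for arbitrary test functions. This is the reason for the hypothesis on the local components. We also prove no global result over number fields.

\paragraph{Organization of this article.}
In \S\ref{subsec. local} we estimate the dimensions of the varieties that underlie $I$ and $J$. We put them in families in \S\ref{subsec. families}, prove purity in \S\ref{subsec. purity}, and determine the supports in \S\ref{subsec. support}. The computation in rank one is in \S\ref{subsec. finite}. Theorem \ref{thm. fundamental lemma} is proved in \S\ref{subsec. proof} and Theorem \ref{thm. shimura} in \S\ref{subsec. consequences}.

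\paragraph{Notation and conventions.}
We write $\varpi$ for a uniformizer of $F$, $\BF_q$ for the residue field, and $\eta$ for the quadratic character of $\BF_q^\times$. When $p$ is odd and $\psi$ has conductor $O$, the groups $K$ and $N(O)$ have volume $1$. The fundamental weights are $\omega_i$ and their sum is $\rho$. For a coweight $\beta=\sum\beta_i\alpha_i^\vee$ we put $|\beta|=\pair{\rho,\beta}=\sum\beta_i$, and we write $\beta\geq0$ if all $\beta_i\geq0$. The order of $t\in T(F)$ is the coweight $\ord t$ with $t\in\varpi^{\ord t}T(O)$. The \emph{big cell} is $N^-TN$, where $N^-=\tau(N)$. Sheaves have coefficients in $\ol{\mathbb Q}_\ell\simeq\mathbb C$. We fix a nontrivial character $\psi_0$ of $\BF_q$, and write $\CL_\psi(f)$ for the Artin--Schreier sheaf of a function $f$.

\section{Kloosterman complexes}\label{sec. complexes}

In this section $p$ does not divide $2|Z(G)|$, and $k=\ol\BF_q$.

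\subsection{Local varieties}\label{subsec. local}

Put $\bO=k[[z]]$ and $\bF=k((z))$. In this subsection $K=G(\bO)$. Let $S^\mu$ and $S_-^\mu$ be the orbits of $z^\mu$ in $G(\bF)/K$ under $N(\bF)$ and $N^-(\bF)$. We identify $S^0$ with $N(\bF)/N(\bO)$. We use the following standard facts \cite{mv,np,bfgm}, in which $\nu$ is dominant.
\begin{itemize}
\item $S^\mu\cap S_-^\kappa$ is empty unless $\mu\geq\kappa$. It is a variety of dimension at most $|\mu-\kappa|$.
\item $S^\kappa\cap Kz^{-\nu}K/K$ is empty unless $\kappa\geq-\nu$. It is a variety of dimension at most $|\kappa+\nu|$.
\end{itemize}
For $t\in T(\bF)$ and dominant $\nu$, define
$$Y_t^\nu=\{(n_1,n_2)\in S^0\times S^0:\ \tau(n_1)tn_2\in Kz^{-\nu}K\},\qquad
Z_t=\{n:\ (n,n)\in Y_t^0\}.$$
The \emph{polar part} of $n$ is $\pol(n)=(\chi_i(n)\bmod\bO)_i$. On $Y_t^\nu$ we have two such maps, and we write $\pol=(\pol_1,\pol_2)$.

\paragraph{Reduction to rank one.}
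Fix $i$, and let $M_iU_i$ be the standard parabolic subgroup with simple root $\alpha_i$. Every point of $S^0$ is uniquely of the form $x_i(c)v$, with $c\in z^{-1}k[z^{-1}]$ and $v\in U_i(\bF)/U_i(\bO)$. For two such points,
$$\tau(n_1)tn_2=\tau(v_1)\,m\,v_2,\qquad m=\tau(x_i(c_1))\,t\,x_i(c_2)\in M_i(\bF).$$
With $a=\alpha_i(t)$, the image of $m$ in $\mathrm{PGL}_2(\bF)$ is
\begin{equation}\label{equ. matrix}
\begin{pmatrix}a&ac_2\\-ac_1&1-ac_1c_2\end{pmatrix}.
\end{equation}
Let $\ord a-e$ be the least order of an entry, and put $\kappa=\ord t-e\alpha_i^\vee$. Then $\pair{\alpha_i,\kappa}\leq0$, and $m=k_1z^\kappa k_2$ with $k_1,k_2\in M_i(\bO)$. Conjugating $\tau(v_1)$ by $k_1^{-1}$ and $v_2$ by $k_2$, we see that
\begin{equation}\label{equ. fibre}
\text{the fibre of $Y_t^0$ over $(c_1,c_2)$ embeds in $Y^0_{z^\kappa}$.}
\end{equation}

\begin{lem}\label{lem. two-sided}
Put $d=|\ord t+\nu|$.
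\begin{enumerate}
\item $Y_t^\nu$ is empty unless $\ord t+\nu\geq0$. It is a variety of dimension at most $d$. If $\ord t=-\nu$, it is the point $(1,1)$.
\item If $d\geq1$, then $\pol$ is non-constant on each irreducible component of dimension $d$.
\item If $\nu=0$ and $d\geq2$, the image under $\pol$ of each such component has dimension at least $2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\mu=\ord t$, and stratify $Y_t^\nu$ by the coweight $\xi$ such that $tn_2\in N^-(\bF)z^\xi K$. On a stratum, $n_2$ lies in $S^0\cap S_-^{\xi-\mu}$. For fixed $n_2$, the point $n_1$ runs over a copy of $S^\xi\cap Kz^{-\nu}K/K$. Hence $-\nu\leq\xi\leq\mu$, and the stratum has dimension at most $|\mu-\xi|+|\xi+\nu|=d$. The torus $T$ acts on $Y_t^\nu$ by $(n_1,n_2)\mapsto(b^{-1}n_1b,bn_2b^{-1})$, and no point other than $(1,1)$ can be fixed. This proves (1).

Let $\Gamma$ be a component of dimension $d$ on which $\pol_2=0$. We claim that $n_2=1$ on $\Gamma$. By the dimension count, the generic stratum of $\Gamma$ projects densely onto an irreducible component $V$ of $S^0\cap S_-^{\xi-\mu}$. For each $i$, the variety $V$ lies in $U_i(\bF)K/K$, so it is a component of $(U_i(\bF)K/K)\cap S_-^{\xi-\mu}$. The connected group $x_{-i}(k)$ preserves this intersection, and therefore preserves $V$. These groups generate $N^-(k)$, so $N^-(k)$ preserves $V$.

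Let $y\in V$, say $y\in Kz^\theta K/K$ with $\theta$ dominant. The set of $g\in G(k)$ with $gy\in S^\theta$ contains a dense open set, and is stable under left multiplication by $B(k)$. So it meets $N^-(k)$. Since $N^-(k)y\subset S^0$, we get $\theta=0$. This proves the claim, and shows that $\xi=\mu$.

By symmetry, $\pol_1=0$ forces $n_1=1$. If $\pol$ is constant on $\Gamma$, it vanishes by $T$-equivariance, and then $\Gamma$ is a point. This proves (2). When $\nu=0$ only $\xi=0$ occurs, so we have also shown:
\begin{equation}\label{equ. one-sided}
\text{if $\nu=0$, $d\geq1$ and $\dim\Gamma=d$, neither $\pol_1$ nor $\pol_2$ vanishes on $\Gamma$.}
\end{equation}

For (3), suppose that $\dim\pol(\Gamma)\leq1$. The torus scales the $j$-th coordinates of $\pol_1$ and $\pol_2$ by $\alpha_j^{\mp1}$. Hence there is an $i$ such that all coordinates of index $j\neq i$ vanish on $\Gamma$. Reduce to rank one at $i$. By \eqref{equ. one-sided} there is a point of $\Gamma$ with $c_1\neq0$ and $c_2\neq0$. The fibre of $\Gamma$ over $(c_1,c_2)$ has an irreducible component $\Gamma'$ of dimension at least $d-1$. By \eqref{equ. fibre} and (1), this forces $e\leq1$.

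Since $\ord(ac_1)<\ord a$, we get $e=1$, and both $c_1$ and $c_2$ have simple poles. Thus
$$\ord(1-ac_1c_2)\geq\ord a-1>\ord(ac_1c_2).$$
It follows that $\ord(ac_1c_2)=0$, so $\ord a=2$ and $\pair{\alpha_i,\kappa}=0$. Then $z^\kappa$ is central in $M_i$, and we may take $k_2=1$. Now $\Gamma'$ embeds in $Y^0_{z^\kappa}$ with second coordinate $v_2$, so $\pol_2$ vanishes on its image. Its dimension is $d-1=|\kappa|\geq1$, which contradicts \eqref{equ. one-sided}.
\end{proof}

\begin{lem}\label{lem. symmetric}
Let $\beta=\ord t\neq0$, and let $\Gamma\subset Z_t$ be an irreducible subvariety. Then $2\dim\Gamma\leq|\beta|-1$. If $|\beta|\geq2$, then
$$2\dim\Gamma-\dim\pol(\Gamma)\leq|\beta|-2.$$
\end{lem}

\begin{proof}
We use induction on $|\beta|$. Since $\beta\geq0$ and $\beta\neq0$, there is an $i$ with $\pair{\alpha_i,\beta}>0$. Reduce to rank one at $i$, with $c_1=c_2=c$. After shrinking $\Gamma$ we may assume that $e$ is constant on it. Put $l=-\pair{\alpha_i,\kappa}\geq0$. Then $\ord a=2e-l>0$, so $e\geq1$.

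A binary quadratic form over $\bO$ can be diagonalized, as $p$ is odd. So $m=\tau(k_1)t'k_1$, with $k_1\in M_i(\bO)$ and $t'\in T(\bF)$ of order $\kappa$. Hence the fibre of $Z_t$ over $c$ embeds in $Z_{t'}$.

The possible values of $c$ satisfy $\ord(1-ac^2)\geq e-l$. If $e\leq l$, this gives $2\ord c\geq-e$. If $e>l$, it forces $l$ to be even, and determines $c$ modulo $z^{-l/2}\bO$ up to sign. In both cases $c$ varies in a set of dimension at most $\min(e,l)/2$.

If $\kappa=0$, then $l=0$ and $Z_{t'}$ is a point. So $\Gamma$ is a point, and both assertions hold. If $\kappa\neq0$, induction gives
$$2\dim\Gamma\leq e+|\kappa|-1=|\beta|-1.$$
If equality holds, then $c$ varies in a set of dimension $e/2>0$, so $\dim\pol(\Gamma)\geq1$.
\end{proof}

\subsection{Families}\label{subsec. families}

Fix a dominant coweight $\lambda$ and a coweight $\beta\geq0$. Everything in this subsection is defined over $\BF_q$.

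\paragraph{The base.}
Let $\CA_0$ be the affine space of tuples $(Q_i)$ of monic polynomials in $z$, with $\deg Q_i=\beta_i$. Put $Q=z\prod Q_i$. Let $\CA_0^\circ$ be the open set where $Q$ has simple roots. For an $R$-point of $\CA_0$, let $O_Q$ be the $Q$-adic completion of $R[z]$, and put $F_Q=O_Q[Q^{-1}]$. This gives loop groups $L^+G$, $LG$, $LN$ and a Grassmannian $\Gr=LG/L^+G$ over $\CA_0$.

Let $\CA\to\CA_0$ be the smooth group scheme with points $u\in T(O_Q/Q^M)$, for a large integer $M$. Let $\CA^\circ$ be the preimage of $\CA_0^\circ$. To a point of $\CA$ we attach
\begin{equation}\label{equ. t}
t=z^{-2\lambda}\prod_i\alpha_i^\vee(Q_i)\cdot u\in T(F_Q).
\end{equation}

\paragraph{The spaces.}
Let $v_\omega$ be the highest vector of the Weyl module of a dominant weight $\omega$. Let $\ol S{}^\lambda\subset\Gr$ be the locus of the classes of those $g$ for which every $z^{\pair{\omega,\lambda}}g^{-1}v_\omega$ is integral. It contains as an open subset the orbit $S^\lambda$ of $z^\lambda$ under $LN$. Let $LG^{2\lambda}\subset LG$ be the preimage of the closure of the orbit of $z^{-2\lambda}$, which consists of modifications at the point $z=0$ only. Define spaces over $\CA$ by
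\begin{align*}
\ol Y_1&=\{g\in\ol S{}^\lambda:\ \tau(g)tg\in L^+G\},\\
\ol Y_2&=\{(g_1,g_2)\in\ol S{}^0\times\ol S{}^0:\ \tau(g_1)tg_2\in LG^{2\lambda}\}.
\end{align*}
For $\ep\in\{1,2\}$, let $j:Y_\ep\to\ol Y_\ep$ be the open subset where $g\in S^\lambda$, respectively $g_1,g_2\in S^0$.

The spaces $\ol Y_\ep$ are projective over $\CA$. Indeed, let $v_\omega^*$ be the $N^-$-invariant covector dual to $v_\omega$. On $\ol Y_2$ the vector $g_2^{-1}v_\omega$ is integral, and
$$v_\omega^*\,tg_2=v_\omega^*\,\tau(g_1)^{-1}\cdot\tau(g_1)tg_2$$
has bounded poles. The map $g\mapsto(g^{-1}v_\omega,v_\omega^*g)$, for a suitable finite set of $\omega$, is a closed embedding of $G$. So $g_2$ has bounded poles. The same argument applies to $g_1$ and to $\ol Y_1$.

These bounds do not depend on $u$. The group $T(1+Q^MO_Q)$ consists of squares, and for large $M$ it acts trivially on the bounded sets that occur. So none of our constructions depends on the lift of $u$ to $T(O_Q)$.

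\paragraph{The sheaves.}
Let $\CD$ be the ample generator of the Picard group of $\Bun_G$ on $\BP^1$ \cite{fa}. Its pullback to $\Gr$ defines a central extension $\widehat{LG}$ of $LG$ by $\mathbb G_m$. This extension splits over $L^+G$, $LN$ and $LN^-$, and is compatible with factorization. In particular the formula for $s(t)$ makes sense in $\widehat{LG}$. At a point of $\CA$ over a finite field, push the rational points of $\widehat{LG}$ out along $\eta$. The result is the product of the double covers $\wt G(F_x)$ over the places $x$ dividing $Q$, with their central subgroups $\{\pm1\}$ identified (see \cite[\S12]{bd}).

The orbit of $z^{-2\lambda}$ carries an equivariant $\eta$-monodromic local system of rank one. Let $\CI$ be its intersection complex. We place it in degree $0$ on the open orbit, and give it trace $1$ at $s(z^{-2\lambda})$. It is pulled back from the punctured line bundle over the Hecke stack $\Hk=L^+G\bs LG^{2\lambda}/L^+G$ at the point $0$. As usual we replace the left factor $L^+G$ by a quotient of finite type.

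Write $\Res$ for the sum of the residues along $Q$ with respect to $dz$. Define
\begin{align*}
\CL_1&=\CL_\psi(2\Res\chi(n))&&\text{at the point $nz^\lambda$ of $Y_1$,}\\
\CL_2&=\CI\bigl(\tau(n_1)s(t)n_2\bigr)\otimes\CL_\psi\bigl(\Res(\chi(n_1)+\chi(n_2))\bigr)&&\text{at the point $(n_1,n_2)$ of $Y_2$.}
\end{align*}
The \emph{Kloosterman complex} $\CK_\ep$ is the direct image with compact support of $\CL_\ep$ on $\CA$.

\subsection{Purity}\label{subsec. purity}

Let $\dim U$ denote the relative dimension of $\CA$ over $\CA_0$.

\begin{prop}\label{prop. purity}
The variety $Y_\ep$ has pure dimension $D_\ep=\dim U+\ep|\beta|$. The complex $\CK_\ep$ is pure. Up to a Tate twist, the Verdier dual of $\CK_\ep[D_\ep]$ is the same complex formed with $\psi_0^{-1}$.
\end{prop}

\begin{proof}
We show that $j_!\CL_\ep=j_*\CL_\ep$, and that $\CL_\ep[D_\ep]$ is a pure perverse sheaf whose dual is obtained by inverting $\psi_0$. The proposition then follows from Deligne's theorem, because $\ol Y_\ep$ is projective over $\CA$.

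\emph{Step 1: Whittaker sheaves.}
Let $\CB^\lambda$ be Drinfeld's compactification of the stack of $N$-bundles on $\BP^1$, twisted by $\rho^\vee$ of the canonical bundle, with poles bounded by $\lambda$ at $0$. Its open stratum carries the Whittaker sheaf $\Psi^\lambda$. By \cite[Theorem 2]{fgv} this sheaf is clean, that is, its extensions by $!$ and $*$ to $\CB^\lambda$ agree.

The line bundle $\CD$ is canonically trivial on the open stratum of $\CB^0$. So $\Psi^0$ defines an $\eta$-monodromic sheaf $\Psi_\eta$ on the punctured line bundle. This sheaf is also clean \cite{ga,ly}. The reason is that its extensions are equivariant for loop groups of $N$ at auxiliary points, whereas the boundary strata have non-dominant labels and support no such sheaf.

Regluing along $Q$ defines a map $\gl:\ol S{}^\lambda\to\CB^\lambda$. The preimage of the open stratum is $S^\lambda$, and there $\Psi^\lambda$ pulls back to the Artin--Schreier sheaf of $\Res\chi(n)$. Consider
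\begin{align*}
\Theta_1&:\ol Y_1\times LN\to\CB^\lambda,&(g,n)&\mapsto\gl(ng),\\
\Theta_2&:\ol Y_2\times LN^2\to\CB^0\times\CB^0\times\Hk,&(g_1,g_2,n_1,n_2)&\mapsto\bigl(\gl(n_1g_1),\gl(n_2g_2),\tau(g_1)tg_2\bigr).
\end{align*}
The products on the left are over $\CA$.

\emph{Step 2: $\Theta_\ep$ has the infinitesimal lifting property.}
Let $R'\to R$ be a small extension of local Artin $k$-algebras. Take an $R$-point $(t,g,n)$ of the source of $\Theta_1$, and a lift to $R'$ of its image. The rings $O_Q$ and $F_Q$ over $R'$ do not depend on the lift of $Q$.

Off $Q$, the given lift is a torsor under a unipotent group on an affine scheme, so its trivialization lifts. Hence it equals $\gl(g')$ for a lift $g'$ of $ng$ whose class lies in $\ol S{}^\lambda$. Since $X$ is smooth, $\tau(g)tg$ lifts to a point $x'\in X(O_Q)$ over $R'$. The big cell is open, so
$$\tau(g')^{-1}x'g'^{-1}=\tau(n')^{-1}t'n'^{-1}$$
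for unique lifts $t'$ and $n'$ of $t$ and $n$.

The value $\omega_i(t')$ is obtained by pairing $x'g'^{-1}v_{\omega_i}$ with $g'^{-1}v_{\omega_i}$ under the contravariant form. Therefore $z^{2\pair{\omega_i,\lambda}}\omega_i(t')$ lies in $O_Q$. It lifts $Q_i$ times a unit, so by Weierstrass preparation it is a monic lift of $Q_i$ times a unit. Thus $t'$ has the form \eqref{equ. t}, and $(t',n'^{-1}g',n')$ is the required lift.

For $\Theta_2$, choose lifts $g_1',g_2'$ of $n_1g_1,n_2g_2$ in the same way. Choose a lift $x'\in LG^{2\lambda}$ of $\tau(g_1)tg_2$ that induces the given point of $\Hk$. Then decompose $\tau(g_1')^{-1}x'g_2'^{-1}$ in the big cell. The same bound on $\omega_i(t')$ holds, now because $x'\in LG^{2\lambda}$.

\emph{Step 3: passage to finite dimension.}
Fix $y\in\ol Y_\ep(k)$. Let $N_m\subset LN$ be the smooth $\CA$-scheme of products $\prod_{\alpha>0}x_\alpha(P_\alpha/Q^m)$, where the $P_\alpha$ are polynomials of degree less than $2m\deg Q$. The first order deformations of $\Theta_\ep(y,1)$ form a finite-dimensional space. By Step 2 they all come from $\ol Y_\ep\times LN^\ep$. Elements of $N(Q^mO_Q)$ act trivially near $y$ for large $m$. So for large $m$ they all come from $\ol Y_\ep\times N_m^\ep$.

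For such $m$, the restriction of $\Theta_\ep$ to $\ol Y_\ep\times N_m^\ep$ is smooth at $(y,1)$. Indeed, given a lifting problem for a small extension, Step 2 lifts the component in $\ol Y_\ep$. Lift the other components arbitrarily. The image differs from the prescribed lift by a first order deformation, and we correct it by a tangent vector.

The pullback of $\CL_1$ to $Y_1\times N_m$ is $\Theta_1^*\Psi^\lambda$, formed with the character $\psi_0(2\,\cdot)$, tensored with the Artin--Schreier sheaf of a function on $N_m$. For $\ep=2$, trivialize the three line bundles locally on the target. The lift $s(t)$ trivializes the product of their pullbacks on the whole source. So near $(y,1)$, the pullback of $\CL_2$ is $\Theta_2^*(\Psi_\eta\boxtimes\Psi_\eta\boxtimes\CI)$ tensored with a rank one local system that extends across the boundary. Smooth base change and the K\"unneth formula give $j_!\CL_\ep=j_*\CL_\ep$ near $y$. They also give purity, perversity and duality for $\CL_\ep$, with the shift given by the local dimension of $Y_\ep$.

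\emph{Step 4: dimension.}
By Step 3, $Y_1$ is smooth. Likewise the part of $Y_2$ over the open orbit of $\Hk$ is smooth and dense. It remains to compute tangent spaces there. The directions of $u$ contribute $\dim U$, and we now keep $u$ fixed.

Let $x=\tau(g)tg$ come from a point of $Y_1$. By the Weierstrass argument of Step 2, the tangent space is the cokernel of the map $\mathfrak b(O_Q)\to T_xX(O_Q)$ given by the action of $B$. Measure the determinant of this map by a $G$-invariant volume form on $X$. It is a $B$-semi-invariant function of weight $2\rho$, equal to a nonzero constant times $\rho(t_1)$ at a point $t_1\cdot n$ of the big cell. For $x$ we have $t_1=tz^{2\lambda}$. So the cokernel has length $|\beta|$.

Let $x=\tau(n_1)tn_2$ come from a point of $Y_2$ over the open orbit. In the same way the tangent space is
$$\bigl(\mathfrak g(O_Q)+\Ad(x)\mathfrak g(O_Q)\bigr)\big/\bigl(\mathfrak b^-(O_Q)+\Ad(x)\mathfrak n(O_Q)\bigr).$$
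The index of $\mathfrak g(O_Q)$ in the first lattice is $4|\lambda|$. The relative index of the second lattice in $\mathfrak g(O_Q)$ is the order of the determinant of $\Ad(x):\mathfrak n\to\mathfrak g/\mathfrak b^-$. This determinant is $\rho(t)^2$, of total order $2|\beta|-4|\lambda|$. The sum of the two indices is $2|\beta|$.
\end{proof}

\subsection{Supports}\label{subsec. support}

\begin{prop}\label{prop. support}
The support of every simple perverse constituent of $\CK_\ep$ meets $\CA^\circ$.
\end{prop}

\begin{proof}
Fix a point of $\CA_0(k)$, and let $U$ be the fibre of $\CA$ over it. For each root $x$ of $Q$ put $\beta_x=\sum_i\ord_x(Q_i)\alpha_i^\vee$. Then $U=\prod_xU_x$, where $U_x$ is a group of jets of $T$ at $x$. The restriction of $\CK_\ep$ to $U$ is the external tensor product of local complexes $\CK_x$ on the $U_x$. We claim that $\CK_x$ lies in perverse degrees at most $\dim U_x+c_x$, where
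\begin{equation}\label{equ. bound}
c_x=\begin{cases}
0&\text{if $x=0$ and $\beta_0=0$,}\\
\ep|\beta_x|-2&\text{if $x\neq0$ and $|\beta_x|\geq2$,}\\
\ep|\beta_x|-1&\text{otherwise.}
\end{cases}
\end{equation}
In the first case the fibres are points, by Lemma \ref{lem. two-sided}(1). If $\ep=1$ and $x=0$, the fibres are the varieties $Z_{tz^{2\lambda}}$, and the first assertion of Lemma \ref{lem. symmetric} suffices.

In the remaining cases, write $t=t_0u$ with $t_0$ fixed. Pull $\CK_x$ back along the smooth surjection $b\mapsto u=b^2$ if $\ep=1$, and along $(b_1,b_2)\mapsto u=b_1b_2$ if $\ep=2$. Conjugating $n$ by $b$, respectively $n_1$ by $b_1$ and $n_2$ by $b_2$, identifies all fibres with the fibre $V$ at $t_0$. The argument of the Artin--Schreier sheaf becomes the residue pairing of $\pol$ with the jets $\alpha_i(b)^{-1}$, respectively $\alpha_i(b_1)^{-1}$ and $\alpha_i(b_2)^{-1}$. These jets depend on $b$, $b_1$, $b_2$ through an \'etale map, because $p\nmid|Z(G)|$.

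Up to a rank one local system on the base, we have therefore obtained the unshifted Fourier transform of $\pol_!\mathcal F$. Here $\mathcal F$ is the constant sheaf on $V$ if $\ep=1$, and the pullback of $\CI$ if $\ep=2$. The shifted Fourier transform is $t$-exact \cite{lau}. So it suffices to show that $\pol_!\mathcal F$ lies in perverse degrees at most $c_x$.

Partition $V$ into irreducible locally closed subsets $\Gamma$ on which $\pol$ has fibres of constant dimension. If $\mathcal F|_\Gamma$ lies in degrees at most $a$, then $\Gamma$ contributes to perverse degrees at most
$$a+2\dim\Gamma-\dim\pol(\Gamma).$$
For $\ep=1$ we have $a=0$, and Lemma \ref{lem. symmetric} gives \eqref{equ. bound}.

For $\ep=2$, put $\nu=2\lambda$ if $x=0$ and $\nu=0$ otherwise. We may assume that $\Gamma$ lies in one $Y_{t_0}^{\nu'}$, with $\nu'\leq\nu$. If $\nu'<\nu$, then $a<2|\nu-\nu'|$ and $\dim\Gamma\leq|\beta_x|-|\nu-\nu'|$. This happens only for $x=0$, and gives the bound $2|\beta_x|-1$. If $\nu'=\nu$, then $a=0$ and we apply Lemma \ref{lem. two-sided}. This proves the claim.

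By Proposition \ref{prop. purity} and \cite{bbd}, over $k$ the complex $\CK_\ep$ is a direct sum of shifted simple perverse sheaves. Suppose that $P[-i]$ is a summand whose support misses $\CA^\circ$. Let $E$ be the closure of the image of the support in $\CA_0$, and apply the claim at a general point of $E$. The restriction of $P[-\dim E]$ to $U$ is a nonzero perverse sheaf. Hence
$$i\leq\dim E+\dim U+\sum_xc_x.$$
Now $\dim E$ is at most the number of distinct nonzero roots of $Q$. Since the point is not in $\CA_0^\circ$, either $\beta_0\neq0$ or $|\beta_x|\geq2$ for some $x\neq0$. So \eqref{equ. bound} gives $i<D_\ep$.

The dual of $P$ occurs in degree $2D_\ep-i$ in the complex formed with $\psi_0^{-1}$. The same argument gives $2D_\ep-i<D_\ep$, a contradiction.
\end{proof}

\section{Distinction}\label{sec. distinction}

\subsection{Finite fields}\label{subsec. finite}

The only exponential sum we need is Sali\'e's. For $b\in\BF_q^\times$,
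\begin{equation}\label{equ. salie}
\sum_{v\in\BF_q^\times}\eta(v)\,\psi_0(v+b/v)=\Bigl(\sum_{v\in\BF_q^\times}\eta(v)\psi_0(v)\Bigr)\sum_{y^2=b}\psi_0(2y).
\end{equation}
Let $F$ be a local function field of odd characteristic, and let $\psi$ have conductor $O$. Recall that $\gamma(a)=1$ if $\ord a$ is even. If $\ord a=1$, then
$$q^{1/2}\gamma(a)=\sum_{v\in\BF_q^\times}\eta(v)\psi(v/a),\qquad\gamma(ua)=\eta(u)\gamma(a)\quad(u\in O^\times).$$

\begin{lem}\label{lem. rank one}
If $\ord t=\alpha_i^\vee$, then $J(t,f_0)=\Delta(t)I(t,\Phi_0)$.
\end{lem}

\begin{proof}
Write $t=\prod\alpha_j^\vee(a_j)$ and $\alpha_i(t)=a_i^2/b$. Here $b$ is a product of odd powers of the units $a_j$, where $j$ runs over the neighbours of $i$.

In the reduction to rank one at $i$, a nonempty fibre has $\kappa\geq0$ and $\pair{\alpha_i,\kappa}\leq0$. So $\kappa=0$, and the fibre is the point $v_1=v_2=1$. By \eqref{equ. matrix}, the points of $Y_t^0$ are the pairs $(x_i(c_1),x_i(c_2))$ with simple poles and $\alpha_i(t)c_1c_2\equiv1\bmod\varpi$. In particular
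$$I(t,\Phi_0)=\sum_{y\in\BF_q,\ y^2\equiv b}\psi(2y/a_i).$$

Take $c_2=c$ and $c_1=(\alpha_i(t)c)^{-1}$. In $\wt G(F)$ we have
$$\tau(x_i(c_1))\,s(t)\,x_i(c)=s(t)\,x_{-i}(-c^{-1})\,x_i(c)=x_i(-\alpha_i(t)c)\cdot s(t)\wt h_i(c)\cdot w_i(1).$$
The two outer factors on the right lie in $K$. The neighbours of $i$ either all follow $i$ or all precede it in our numbering. Put $\delta=1$ in the first case and $\delta=0$ in the second. By \eqref{equ. steinberg},
$$f_0\bigl(s(t)\wt h_i(c)\bigr)=(c,b)^\delta(a_i,c).$$
For $c=v/a_i$ with $v\in\BF_q^\times$, this equals $\eta(b)^\delta\eta(-v)$. Hence \eqref{equ. salie} gives
$$J(t,f_0)=\eta(b)^\delta\sum_v\eta(-v)\,\psi\Bigl(\frac{v+b/v}{a_i}\Bigr)=\eta(b)^\delta\,q^{1/2}\gamma(-a_i)\,I(t,\Phi_0).$$
Finally $I(t,\Phi_0)=0$ unless $\eta(b)=1$, and $\Delta(t)=q^{1/2}\gamma(-a_i)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm. fundamental lemma}}\label{subsec. proof}

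\paragraph{Hecke functions.}
The Satake transform of a genuine spherical function $f$ is
$$\widehat f=\sum_\mu q^{-|\mu|}\Bigl(\int_{N(F)}f\bigl(s(\varpi^\mu)n\bigr)dn\Bigr)e^{-\mu}.$$
It determines $f$. For $h\in\CH$ we define $\widehat h$ in the same way. Let $P_\lambda$ be the Hall--Littlewood polynomial with parameter $q^{-1}$, and let $[2]$ denote the substitution $e^\mu\mapsto e^{2\mu}$. Macdonald's formula and its analogue for the cover read
\begin{equation}\label{equ. macdonald}
\widehat{h_\lambda}=q^{|\lambda|}P_\lambda,\qquad\widehat{f_{2\lambda}}=q^{2|\lambda|}P_\lambda^{[2]}.
\end{equation}
The second formula holds because the genuine Iwahori--Hecke algebra has the Bernstein presentation of an affine Hecke algebra, with parameter $q$ and coroots $2\alpha^\vee$ \cite{sa,mc,gg}. Thus $\widehat{\Sh(h)}=\widehat h^{[2]}$, and $\Sh$ is a homomorphism.

Let $\mathrm{ch}_\lambda$ be the Weyl character of highest weight $\lambda$. Define $H_\lambda\in\CH$ by $\widehat{H_\lambda}=q^{|\lambda|}\mathrm{ch}_\lambda$. These functions form a basis of $\CH$. In the form given in \cite{fgkv,np}, the Casselman--Shalika formula says that
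$$\int_{N(F)}H_\lambda(\varpi^{-\mu}n)\,\psi(2\chi(n))\,dn$$
equals $1$ for $\mu=\lambda$ and $0$ otherwise. Substituting $g\mapsto g^{-1}n$ in the definition of $H_\lambda*\Phi_0$, we obtain
\begin{equation}\label{equ. cs}
I(t,H_\lambda*\Phi_0)=\sum_{n\varpi^\lambda K\in N(F)\varpi^\lambda K/K}\Phi_0(t\cdot n\varpi^\lambda)\,\psi(2\chi(n)).
\end{equation}

\begin{lem}\label{lem. satake}
For $F=\BF_q((z))$, the trace function $F_\lambda$ of $\CI$ equals $q^{|\lambda|}\Sh(H_\lambda)$.
\end{lem}

\begin{proof}
We must show that $q^{-2|\lambda|}\widehat{F_\lambda}=\mathrm{ch}_\lambda^{[2]}$. A coefficient of the left side is the normalized trace of Frobenius on the compactly supported cohomology of $\CI$ along a semi-infinite orbit. This cohomology is concentrated in the top degree \cite{mv,fl,zhao}. It has a basis indexed by those components of the intersection with the open orbit on which the local system is trivial. The normalized Frobenius permutes this basis up to signs. So if we replace $q$ by $q^n$, each coefficient is a periodic function of $n$.

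On the orbit of $z^{-\nu}$ with $\nu<2\lambda$, the function $F_\lambda$ is $O(q^{n(|2\lambda-\nu|-1/2)})$. By the dimension bounds recalled in \S\ref{subsec. local}, these orbits contribute $O(q^{-n/2})$ to each coefficient. By \eqref{equ. macdonald} the open orbit contributes $P_\lambda^{[2]}$, which tends to $\mathrm{ch}_\lambda^{[2]}$ as $n\to\infty$. A convergent periodic sequence is constant.
\end{proof}

\paragraph{Positive characteristic.}
Let $F=\BF_q((z))$. Every character of conductor $O$ has the form $x\mapsto\psi_0(\Res(b^2x\,dz))$, with $b\in O^\times$ and a suitable $\psi_0$. Conjugating $N$ by $(2\rho^\vee)(b)$ reduces us to $b=1$. This multiplies $t$ by a square in $T(O)$, and does not change $\Delta$. By Lemma \ref{lem. satake} it remains to prove
\begin{equation}\label{equ. goal}
J(t,F_\lambda)=q^{|\lambda|}\Delta(t)\,I(t,H_\lambda*\Phi_0).
\end{equation}
Put $\beta=\ord t+2\lambda$. By Lemma \ref{lem. two-sided}(1) and \eqref{equ. cs}, both sides vanish unless $\beta\geq0$. If $\beta=0$, both sides equal $1$.

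Form the families of \S\ref{subsec. families} for $\lambda$ and $\beta$. Let $y$ be a point of $\CA$ over a finite extension $\BF_{q'}$, and let $t$ now be given by \eqref{equ. t}. At each place $x$ of $\BF_{q'}(z)$ we use the character obtained from $\psi_0$ by residue and trace. It has conductor $O_x$ for $x\neq\infty$. The Grothendieck--Lefschetz formula and \eqref{equ. cs} give
\begin{align*}
\tr(\CK_1,y)&=I_0(t,H_\lambda*\Phi_0)\prod_{x\mid Q,\ x\neq0}I_x(t,\Phi_0),\\
\tr(\CK_2,y)&=J_0(t,F_\lambda)\prod_{x\mid Q,\ x\neq0}J_x(t,f_0).
\end{align*}
Put $\delta(y)=q'^{|\lambda|}\prod_{x\mid Q}\Delta_x(t)$. Lemma \ref{lem. rank one} and the case $\beta=0$ show that
\begin{equation}\label{equ. traces}
\tr(\CK_2,y)=\delta(y)\tr(\CK_1,y)
\end{equation}
for all $y\in\CA^\circ(\BF_{q'})$.

Next we compute $\delta$ on all of $\CA$. Write $u=\prod\alpha_i^\vee(u_i)$, and let $\mathrm{N}_i$ be the norm of $u_i$ from $\BF_{q'}[z]/Q_i$ to $\BF_{q'}$. It is an invertible regular function on $\CA$. Apply Weil's product formula to $\gamma(-Q_i)$, noting that $Q_i/z^{\beta_i}$ is a square at $\infty$. We get
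$$\delta(y)=\prod_i\eta(\mathrm{N}_i)\cdot q'^{\beta_i/2}\gamma_\infty(-z^{\beta_i})^{-1}.$$
The factor $q'^{\beta_i/2}\gamma_\infty(-z^{\beta_i})^{-1}$ is a power of $q'$ if $\beta_i$ is even. It is a power of $q'$ times a quadratic Gauss sum if $\beta_i$ is odd. By the Hasse--Davenport relation, $(-1)^{|\beta|}\delta$ is the trace function of a rank one local system $\mathcal M$ on $\CA$.

By \eqref{equ. traces} and the Chebotarev theorem \cite[1.1.2]{lau}, the complexes $\CK_2$ and $\CK_1\otimes\mathcal M[-|\beta|]$ have the same class in the Grothendieck group of $\CA^\circ$. Restriction to $\CA^\circ$ is injective on the subgroup spanned by the simple perverse sheaves whose support meets $\CA^\circ$. By Proposition \ref{prop. support}, the two classes therefore agree on $\CA$. So \eqref{equ. traces} holds for all $y$. At the $\BF_q$-points with $Q_i=z^{\beta_i}$ it is \eqref{equ. goal}. This proves part (1) of the theorem.

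\paragraph{Characteristic zero.}
We have proved, for all $\lambda$, $t$ and $\psi$ of conductor $O$, the identity
\begin{equation}\label{equ. explicit}
J(t,f_{2\lambda})=q^{|\lambda|}\Delta(t)\,I(t,h_\lambda*\Phi_0).
\end{equation}
Following an idea of \cite{cch}, we transfer it once, treating $\lambda$ as a variable. We check that the integrands are constructible exponential functions of all the variables, in the sense of \cite{cl}.

On the right side this is clear, since $\Delta$ is a product of integral powers of $q$ and Gauss sums. On the left side, the value of $f_{2\lambda}$ at $\tau(n_1)s(t)n_2$ is $\zeta\in\{\pm1\}$ exactly when
$$\tau(n_1)s(t)n_2=\zeta\,k_1s(b^2)k_2$$
for some $b\in T(F)$ of order $-\lambda$ and some $k_1,k_2\in K$. Every element of $K$ is a product of a bounded number of integral root elements. Matsumoto's formulas compute products in $\wt G(F)$ by a bounded number of Hilbert symbols of coordinates on Bruhat cells. The Hilbert symbol is definable, so the displayed condition is definable.

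All the integrals converge absolutely. The transfer principle \cite[Theorem 9.2.4]{cl}, in the form given in \cite{cgh}, now applies. It says that for $p$ larger than a constant depending only on these formulas, the validity of \eqref{equ. explicit} for all $\lambda$, $t$ and $\psi$ depends only on the residue field. This proves part (2).\qed

\subsection{Consequences}\label{subsec. consequences}

We now prove Theorem \ref{thm. shimura}. Outside a finite set $\Sigma$ of places we will use Theorem \ref{thm. fundamental lemma}. At the places of $\Sigma$ we will use test functions supported in the big cell, and the next lemma shows that there are enough of them. Write $\wt G_\Sigma$ for the double cover of $\prod_{v\in\Sigma}G(F_{0,v})$.

\begin{lem}\label{lem. big cell}
Let $D$ be a genuine distribution on $\wt G_\Sigma$ that transforms by generic characters under $N^-$ on the left and $N$ on the right. Let $V$ be the representation, under left translation, on the test functions $f_2$ modulo the kernel of the pairing $D(f_1*f_2)$. Suppose that $V$ is admissible. If $D$ vanishes on the big cell, then the Jacquet module of $V$ along $B^-$ is zero.
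\end{lem}

\begin{proof}
The functions $f_1$, modulo the kernel on the other side, form the contragredient $V^\vee$. The representation $V$ is a quotient of one compactly induced from a generic character of $N$. For $w\neq1$, the group $N\cap w^{-1}N^-w$ contains a simple root subgroup. So only the open Bruhat cell contributes to the $N^-$-coinvariants. Hence $V_{N^-}$ is spanned by the images of functions $f_2$ supported in the big cell. In the same way, $(V^\vee)_N$ is spanned by the images of functions $f_1$ supported there.

Let $a=s(b^2)$ strictly contract $N^-$. It is central in the cover of $T$. For such $f_1$ and $f_2$ and large $m$, the function $f_1*\delta_{a^m}*f_2$ is supported in the big cell, so $D$ vanishes on it. For large $m$, Casselman's theorem computes this matrix coefficient by the perfect pairing between $V_{N^-}$ and $(V^\vee)_N$; see \cite{bj} for covers. The element $a$ acts invertibly and locally finitely on $V_{N^-}$. Hence the images of $f_1$ and $f_2$ pair to zero, and $V_{N^-}=0$.
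\end{proof}

\begin{proof}[Proof of Theorem \ref{thm. shimura}]
Choose $\Sigma$ nonempty and so large that $\psi_v$ has conductor $O_v$ for $v\notin\Sigma$, and $W$ is nonzero on the $K^\Sigma$-fixed vectors of $\wt\pi$. Let $\BT=\bigotimes_{v\notin\Sigma}\CH_v$. It acts on functions on $G(\BA)$ by right convolution, and on genuine functions through $\Sh$. Let $c$ be the character by which it acts on $\wt\pi^{K^\Sigma}$.

For a genuine test function $f=f_\Sigma\otimes f_0^\Sigma$, form the Poincar\'e series
$$P_f(g)=\int_{N(F_0)\bs N(\BA)}\sum_{\xi\in G(F_0)}f(\tau(n)\xi g)\,\psi(\chi(n))\,dn.$$
It is compactly supported on $G(F_0)\bs\wt G(\BA)$. At a fixed level, $W$ is the inner product with a compactly supported function. The algebra $\Sh(\BT)$ acts on the genuine $L^2$-space by bounded operators, and is stable under adjoints. So there is a complex measure $m_f$ on a compact space of Hermitian characters of $\BT$ such that
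\begin{equation}\label{equ. measure}
W(P_f*\Sh(h))=\int c'(h)\,dm_f(c')\qquad(h\in\BT).
\end{equation}
Its mass at $c$ is $D(f_\Sigma)=W(\mathrm{pr}_cP_f)$, where $\mathrm{pr}_c$ is the projection onto the $c$-eigenspace $V_c$. This space lies in the discrete spectrum, and is an admissible representation of $\wt G_\Sigma$ \cite{mw}.

Let $n_0$ be the standard lift of the longest Weyl element. Then $\chi(n_0C(n)n_0^{-1})=-\chi(n)$ for $n\in N$. Writing $R$ for right translation, unfolding gives
$$\pair{P_f,\phi}=\int_{G(\BA)}f(g)\,\ol{W(R(n_0g)\phi)}\,dg.$$
Hence a translate of $D$ is the sum of the positive semidefinite Bessel distributions of the irreducible summands of $V_c$. The one attached to $\wt\pi$ is nonzero. So the representation $V$ of Lemma \ref{lem. big cell} is admissible, and $\wt\pi_\Sigma$ or its contragredient is a constituent of it. Since $\wt\pi$ has principal series type, the lemma gives $f_\Sigma$ supported in the big cell with $m_f(\{c\})\neq0$.

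The function $J(t,f_\Sigma)/\Delta_\Sigma(t)$ is locally constant and compactly supported on $\prod_{v\in\Sigma}T(F_{0,v})$. The big cell of $X$ is isomorphic to $T\times N$. So this function equals $I(t,\Phi_\Sigma)$ for some $\Phi_\Sigma$ supported in the big cell. Put $\Phi=\Phi_\Sigma\otimes\Phi_0^\Sigma$ and
$$\Theta(g)=\sum_{x\in X(F_0)}\Phi(x\cdot g).$$
Only rational points of the big cell contribute to the Whittaker coefficients of $P_f$ and $\Theta$. For $t\in T(F_0)$, the element $s(t)$ is the rational lift of $t$, and $\prod_v\Delta_v(t)=1$ by the product formulas. Unfolding, and applying Theorem \ref{thm. fundamental lemma} at the places outside $\Sigma$, we find for all $h\in\BT$ that
\begin{align*}
W(P_f*\Sh(h))&=\sum_{t\in T(F_0)}J(t,f*\Sh(h))=\sum_{t\in T(F_0)}I(t,h*\Phi)\\
&=\int_{N(F_0)\bs N(\BA)}(\Theta*h)(n)\,\psi(2\chi(n))\,dn.
\end{align*}
Let $\mathfrak a\subset\BT$ be the annihilator of $\Theta$. If $h\in\mathfrak a$, then \eqref{equ. measure} vanishes on $h\BT$. By the Stone--Weierstrass theorem, the measure $c'(h)\,dm_f(c')$ is then zero. As $m_f(\{c\})\neq0$, we conclude that $\mathfrak a\subset\ker c$.

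Let $K'$ be a compact open subgroup that contains $K^\Sigma$ and fixes $\Theta$. By Xue's theorem \cite{xue}, the space $C_c(G(F_0)\bs G(\BA)/K')$ is a finitely generated $\BT$-module. We let $\BT$ act on it by the transposed action. Let $\mathcal Q$ be its quotient by the functions that pair to zero with $\Theta*\BT$. The annihilator of $\mathcal Q$ is $\mathfrak a$. By Nakayama's lemma, $\mathcal Q/(\ker c)\mathcal Q\neq0$. A nonzero linear form on this space is a function $\phi$ on $G(F_0)\bs G(\BA)/K'$ with $\phi*h=c(h)\phi$. It is an automorphic form, and it satisfies (1).

If $\phi$ is cuspidal, it has compact support. The function $\ol\phi$ pairs nontrivially with $\phi$, so it is nonzero in $\mathcal Q$. Hence it pairs nontrivially with some $\Theta*h$. Unfolding this pairing along the $G(F_0)$-orbits in $X(F_0)$ gives (2).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{bj} D. Ban and C. Jantzen, The Langlands quotient theorem for finite central extensions of $p$-adic groups, Glas. Mat. 48 (2013).
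\bibitem{bbd} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem{bp} R. Beuzart-Plessis, On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad, Invent. Math. 214 (2018).
\bibitem{bfgm} A. Braverman, M. Finkelberg, D. Gaitsgory and I. Mirkovi\'c, Intersection cohomology of Drinfeld's compactifications, Selecta Math. 8 (2002).
\bibitem{bg} A. Braverman and D. Gaitsgory, Crystals via the affine Grassmannian, Duke Math. J. 107 (2001).
\bibitem{bd} J.-L. Brylinski and P. Deligne, Central extensions of reductive groups by $K_2$, Publ. Math. IH\'ES 94 (2001).
\bibitem{cch} W. Casselman, J. Cely and T. Hales, The spherical Hecke algebra, partition functions, and motivic integration, arXiv:1611.05773.
\bibitem{cgh} R. Cluckers, J. Gordon and I. Halupczok, Integrability of oscillatory functions on local fields: transfer principles, Duke Math. J. 163 (2014).
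\bibitem{cl} R. Cluckers and F. Loeser, Constructible exponential functions, motivic Fourier transform and transfer principle, Ann. of Math. 171 (2010).
\bibitem{do} V. C. Do, Le lemme fondamental m\'etaplectique de Jacquet et Mao en \'egale caract\'eristique, Bull. Soc. Math. France 143 (2015).
\bibitem{fa} G. Faltings, Algebraic loop groups and moduli spaces of bundles, J. Eur. Math. Soc. 5 (2003).
\bibitem{fl} M. Finkelberg and S. Lysenko, Twisted geometric Satake equivalence, J. Inst. Math. Jussieu 9 (2010).
\bibitem{fk} Y. Flicker and D. Kazhdan, Metaplectic correspondence, Publ. Math. IH\'ES 64 (1986).
\bibitem{fgkv} E. Frenkel, D. Gaitsgory, D. Kazhdan and K. Vilonen, Geometric realization of Whittaker functions and the Langlands conjecture, J. Amer. Math. Soc. 11 (1998).
\bibitem{fgv} E. Frenkel, D. Gaitsgory and K. Vilonen, Whittaker patterns in the geometry of moduli spaces of bundles on curves, Ann. of Math. 153 (2001).
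\bibitem{ga} D. Gaitsgory, Twisted Whittaker model and factorizable sheaves, Selecta Math. 13 (2008).
\bibitem{gg} W. T. Gan and F. Gao, The Langlands--Weissman program for Brylinski--Deligne extensions, Ast\'erisque 398 (2018).
\bibitem{ja87} H. Jacquet, On the nonvanishing of some $L$-functions, Proc. Indian Acad. Sci. Math. Sci. 97 (1987).
\bibitem{ja91} H. Jacquet, Repr\'esentations distingu\'ees pour le groupe orthogonal, C. R. Acad. Sci. Paris 312 (1991).
\bibitem{ja05} H. Jacquet, Kloosterman identities over a quadratic extension II, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem{lau} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, Publ. Math. IH\'ES 65 (1987).
\bibitem{ly} S. Lysenko, Twisted Whittaker models for metaplectic groups, Geom. Funct. Anal. 27 (2017).
\bibitem{mao} Z. Mao, A fundamental lemma for metaplectic correspondence, J. Reine Angew. Math. 496 (1998).
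\bibitem{mat} H. Matsumoto, Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem{mc} P. McNamara, Principal series representations of metaplectic groups over local fields, Progr. Math. 300, Birkh\"auser (2012).
\bibitem{mv} I. Mirkovi\'c and K. Vilonen, Geometric Langlands duality and representations of algebraic groups over commutative rings, Ann. of Math. 166 (2007).
\bibitem{mw} C. M{\oe}glin and J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge Univ. Press (1995).
\bibitem{ngo1} B. C. Ng\^o, Le lemme fondamental de Jacquet et Ye en caract\'eristique positive, Duke Math. J. 96 (1999).
\bibitem{ngo2} B. C. Ng\^o, Faisceaux pervers, homomorphisme de changement de base et lemme fondamental de Jacquet et Ye, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem{np} B. C. Ng\^o and P. Polo, R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique, J. Algebraic Geom. 10 (2001).
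\bibitem{pr} D. Prasad, A `relative' local Langlands correspondence, arXiv:1512.04347.
\bibitem{ra} S. Raskin, Chiral principal series categories I: finite dimensional calculations, Adv. Math. 388 (2021).
\bibitem{sv} Y. Sakellaridis and A. Venkatesh, Periods and harmonic analysis on spherical varieties, Ast\'erisque 396 (2017).
\bibitem{sw} Y. Sakellaridis and J. Wang, Intersection complexes and unramified $L$-factors, J. Amer. Math. Soc. 35 (2022).
\bibitem{sa} G. Savin, On unramified representations of covering groups, J. Reine Angew. Math. 566 (2004).
\bibitem{wa} C. Wang, Distinction and quadratic base change for regular supercuspidal representations, arXiv:2201.00447.
\bibitem{xue} C. Xue, Finiteness properties of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem{zh} C. Zhang, Distinction of regular depth-zero supercuspidal $L$-packets, arXiv:1605.00744.
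\bibitem{zhao} Y. Zhao, Spectral decomposition of genuine cusp forms over global function fields, preprint (2023).
\end{thebibliography}

\end{document}
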